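\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\g}{\nabla}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
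\newcommand{\step}[1]{\medskip\noindent\underline{\sc #1.}\ }

\begin{document}

\title{\bf Generic well-posedness of the 3D Euler equations and convergence of
approximate deconvolution models at high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider incompressible flows on the 3D torus, with an arbitrary initial
velocity of finite energy. We prove that, for a dense $G_\delta$ set of forces
in $L^1(0,\infty;L^2)$, the Euler equations have a global weak solution which
satisfies the energy equality and is unique among dissipative measure-valued
solutions. For these forces all Leray--Hopf solutions converge strongly to it as
the viscosity vanishes, and the Approximate Deconvolution Model (ADM) computes
their averages to any given accuracy, with an order of deconvolution independent
of the large Reynolds number. The last statement is false for some
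data. The main step is to show that an arbitrarily small change of the force in
$L^1(0,T;L^2)$ prevents any Euler singularity. The same construction joins any
two flows of equal energy and zero momentum by an arbitrarily small force.
\end{abstract}

MCS Classification: 35Q31, 35Q30, 76F65, 76B03, 76B75

\section{Introduction}
According to Kolmogorov's theory, a turbulent solution of the Navier--Stokes
equations
\begin{equation}\label{nse}
\p_t u+\g\cdot(u\otimes u)-\nu\Delta u+\g p=f,\qquad \g\cdot u=0,\qquad u(0)=u_0,
\end{equation}
has about $Re^{9/4}$ active degrees of freedom, where the Reynolds number $Re$
is proportional to $\nu^{-1}$. Large Eddy Simulation (LES) rests on the hope that
an average $\overline u$ of the velocity can be computed at a resolution which
does \emph{not} grow with $Re$.

We work on the 3D torus with the Helmholtz filter $\overline u=Gu$, where
$G=(\Id-\alpha^2\Delta)^{-1}$ and $\alpha>0$ is fixed. The Approximate
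Deconvolution Model of Stolz and Adams~\cite{SA,DE} is
\begin{equation}\label{adm}
\p_t w+\g\cdot(\overline{D_Nw\otimes D_Nw})-\nu\Delta w+\g q=\overline f,\qquad
\g\cdot w=0,\qquad w(0)=\overline{u_0},
\end{equation}
with $D_N=\sum_{n=0}^N(\Id-G)^n$. We call its solution $w_{N,\nu}$. Berselli and
Lewandowski~\cite{BL} argued that an LES model should be judged by its
convergence to the averages of true flows. They proved that, for fixed $\nu>0$,
a subsequence of $\{w_{N,\nu}\}_{N}$ converges to the average of a Leray--Hopf
solution. Dunca and Lewandowski~\cite{DL} obtained rates for regular solutions,
with constants depending on $\nu$.

When $N\to\infty$ with $\nu$ fixed, however, the model ends up resolving the
dissipation scale. What LES needs is the following property: given $T,\eps>0$,
there are $N_0$ and $\nu_0>0$ such that
\begin{equation}\label{goal}
\sup_{0\le t\le T}\|w_{N,\nu}(t)-\overline{u_\nu}(t)\|_{H^1}\le\eps
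\qquad\text{for all }N\ge N_0,\ \ 0<\nu\le\nu_0,
\end{equation}
and for every Leray--Hopf solution $u_\nu$ of~\eqref{nse}.

This is a question about the Euler equations, that is~\eqref{nse} with $\nu=0$.
It is easy as long as they have a Lipschitz solution. But such solutions can
blow up~\cite{Elg}, and blow-up with smooth data has recently been reported
in~\cite{OAI}; see also~\cite{LR}. Weak solutions with the energy inequality are
not unique~\cite{DS}, for a dense set of initial data~\cite{SW}. Limits of
Leray--Hopf solutions are only known to be measure-valued~\cite{DM}. With forces
depending on $\nu$ they can dissipate energy anomalously and depend on the
subsequence~\cite{BD,BCCDS,CP}. To our knowledge, \eqref{goal} has not been
proved for any 3D LES model without a regularity assumption on the flow.

Let $\bH$ be the space of divergence-free $L^2$ fields with zero mean. We take
$u_0\in\bH$ and $f\in L^1(0,\infty;\bH)$, the natural class in which the energy
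estimate is uniform in $\nu$. Our main result is that the pathologies of
weak solutions just listed are exceptional in this class, in the sense of Baire.

\begin{theorem}\label{main}
For every $u_0\in\bH$ there is a dense $G_\delta$ set
$\mathcal G(u_0)\subset L^1(0,\infty;\bH)$ such that the following holds for
$f\in\mathcal G(u_0)$ and all $T<\infty$.
\begin{enumerate}
\item[i)] The Euler equations have a weak solution $u\in C([0,\infty);\bH)$ with
\[
\|u(t)\|^2=\|u_0\|^2+2\int_0^t(f,u)\,ds\qquad\text{for all }t\ge0.
\]
It is the only dissipative solution (Definition~\ref{diss}). In particular it is
the only weak solution with the energy inequality.
\item[ii)] Let $0\le\nu_n\to0$, $u_0^n\to u_0$ in $\bH$ and $f^n\to f$ in
$L^1(0,T;\bH)$. Let $u^n$ be any corresponding dissipative solutions, for
instance Leray--Hopf solutions. Then
\[
\sup_{0\le t\le T}\|u^n(t)-u(t)\|\to0,\qquad \nu_n\int_0^T\|\g u^n\|^2\,dt\to0.
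\]
\item[iii)] As $N\to\infty$ and $\nu\to0$, with no relation between them,
$w_{N,\nu}\to\overline u$ in $C([0,T];H^1)$ and $D_Nw_{N,\nu}\to u$ in
$C([0,T];L^2)$. Hence~\eqref{goal} holds.
\end{enumerate}
\end{theorem}

The closest results are two-dimensional. There, well-posedness for generic data
in $L^2$ goes back to Lions~\cite{Lio}, and it was recently developed by
Galeati~\cite{Gal}, who also treats measure-valued solutions and the inviscid
limit. We use the same Baire argument. It needs a dense set of data with smooth
solutions. In 2D this comes from global regularity, which is not available in
3D. For fixed $\nu>0$, Fursikov~\cite{Fur} showed that the forces with a strong
solution are dense in $L^s(0,T;H^{-1})$ for $s<4/3$, but this norm does not
control the energy. Most of the paper is devoted to the following substitute for
global regularity.

\begin{theorem}\label{dense}
Let $u_0\in\bH$ be smooth and let $\eps>0$.
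\begin{enumerate}
\item[a)] For every $T<\infty$ and $f\in L^1(0,T;\bH)$ there is a smooth force
$f'$, with $\int_0^T\|f'-f\|\,dt<\eps$, for which the Euler equations have a
smooth solution on $[0,T]$ starting from $u_0$.
\item[b)] For every smooth $u_1\in\bH$ with $\|u_1\|=\|u_0\|$ there are $T$ and a
smooth Euler flow going from $u_0$ to $u_1$ in time $T$, whose force satisfies
$\int_0^T\|f'\|\,dt<\eps$.
\end{enumerate}
\end{theorem}

The analogue of a) for the Burgers equation is false, since a small force cannot
absorb the energy lost in a shock. Part b) solves on the 3D torus the problem of
$L^2$-controllability raised by Shnirelman. He treated planar parallel flows
in~\cite{Shn99}, and has announced in lectures a result for the 2D torus.

The word ``generic'' cannot be removed from Theorem~\ref{main}, even if $N$ is
allowed to be arbitrarily large.

\begin{theorem}\label{sharp}
Let $u_0=\operatorname{sign}(\sin x_3)\,\be_1$. There is $c>0$ with the following
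property. For every $\eps>0$ there are a force $f$, independent of $\nu$, with
$\int_0^\infty\|f\|\,dt\le\eps$, and a sequence $\nu_j\to0$, such that for any
choice of Leray--Hopf solutions
\[
\limsup_{j\to\infty}\|w_{N,\nu_j}(1)-\overline{u_{\nu_j}}(1)\|\ge c
\qquad\text{for every }N\in\N.
\]
\end{theorem}

The proof shows that $\overline{u_\nu}(1)$ has no limit as $\nu\to0$. Hence the
conclusion applies to every model whose solution does have such a limit.

\begin{remark}
Our method needs to perturb the force. We claim nothing for $f=0$, for smoother
classes of forces, or about uniqueness at a fixed $\nu>0$. Also, a residual set
need not contain the data of physical interest. What Theorem~\ref{main} says
about anomalous dissipation is that it occurs on no open set of data in the
energy class.
\end{remark}

The idea behind Theorem~\ref{dense} is to store the energy that leaves the large
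scales in fine parallel layers. These layers exert a Reynolds stress on the mean
flow. We show that they can be reoriented almost instantly and almost for free,
so that on time average they produce any prescribed positive stress. Realizing a
stress by oscillations is the principle of convex integration~\cite{Nash,DS}.
There the error in the equation is small in a negative norm, whereas we need it
to be small in $L^2$, so the oscillations must follow the true dynamics. We
borrow several known tools: the Orr mechanism and the lift-up
effect~\cite{Orr,EP} in their short-wave form~\cite{LH}, the approximation of
rearrangements by incompressible flows~\cite{Shn85,BG}, geometric optics with
large amplitude~\cite{Che}, and rapid switching of controls~\cite{War}.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:back} contains the
stability estimates and defines the cost of a path. In Section~\ref{sec:par} we
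join parallel flows of equal energy at no cost. In Section~\ref{sec:ex} we use
this at small scales and prove Theorem~\ref{dense}. In Section~\ref{sec:lim} we
pass to the limit and prove Theorems~\ref{main} and~\ref{sharp}.

\section{General Background}\label{sec:back}
\subsection{Orientation}
The material of this section is standard or elementary. It reduces the study
of~\eqref{nse} and~\eqref{adm} to the search for smooth approximate solutions of
the Euler equations.

\subsection{Function spaces}
The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure. We write
$\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and scalar product, and
$\be_1,\be_2,\be_3$ for the canonical basis. We put $\bH_1=\bH\cap H^1(\T^3)^3$,
with the norm $\|w\|_1=\|G^{-1/2}w\|$. Let $\PP$ be the orthogonal projection
onto $\bH$, and $B(u)=\PP\g\cdot(u\otimes u)$.

A \emph{path} on $[t_0,t_1]$ is a field $U\in C^\infty([t_0,t_1]\times\T^3)^3$
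with $U(t)\in\bH$ for all $t$. Every path solves~\eqref{nse} with the force
\[
\cE_\nu(U)=\p_tU+B(U)-\nu\Delta U.
\]
We write $\cE=\cE_0$. For a path on $[0,T]$ we set
\[
\sigma_\nu(U;u_0,f)=\exp\Big(\int_0^T\|\g U\|_{L^\infty}dt\Big)
\Big(\|u_0-U(0)\|+\int_0^T\|f-\cE_\nu(U)\|\,dt\Big).
\]

\subsection{Dissipative solutions}
\begin{definition}\label{diss}
Let $\nu\ge0$. A dissipative solution of~\eqref{nse} on $[0,T]$ is a pair $(u,R)$
with the following properties. The map $u:[0,T]\to\bH$ is weakly continuous,
$u(0)=u_0$, and $u\in L^2(0,T;\bH_1)$ if $\nu>0$. The stress $R(t)$ is a
weakly$*$ measurable family of measures on $\T^3$ with values in the positive
semi-definite symmetric matrices. Finally,
\[
\p_tu+\PP\g\cdot(u\otimes u+R)-\nu\Delta u=f
\]
in the sense of distributions, and for almost every $t$
\[
\|u(t)\|^2+\int\tr R(t)+2\nu\int_0^t\|\g u\|^2ds\le\|u_0\|^2+2\int_0^t(f,u)\,ds.
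\]
\end{definition}

Leray--Hopf solutions, and weak Euler solutions with the energy inequality, are
dissipative with $R=0$. The admissible measure-valued solutions of~\cite{DM,BDS}
also give such pairs. We recall the relative energy estimate,
see~\cite{Lio,BDS}.

\begin{lemma}\label{stab}
If $(u,R)$ is a dissipative solution and $U$ is a path on $[0,T]$, then for
almost every $t$
\[
y(t):=\|u(t)-U(t)\|^2+\int\tr R(t)+2\nu\int_0^t\|\g(u-U)\|^2ds\le\sigma_\nu(U;u_0,f)^2 .
\]
The resulting bound on $\|u(t)-U(t)\|$ holds for every $t$.
\end{lemma}
\begin{proof}
Test the equation with $U$. Combine the result with the energy inequality for
$u$ and the energy equality for $U$. With $z=u-U$ this gives
\[
y(t)\le\|z(0)\|^2+2\int_0^t(f-\cE_\nu(U),z)\,ds-2\int_0^t\!\!\int\g U:(z\otimes z+R)\,ds.
\]
The integrands are bounded by $\|f-\cE_\nu(U)\|\sqrt y$ and
$\|\g U\|_{L^\infty}\,y$. We conclude by Gronwall's lemma and weak continuity.
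\end{proof}

\subsection{The deconvolution operator}
The operator $\rho_N=D_NG$ has the symbol
$1-\big(\alpha^2|k|^2/(1+\alpha^2|k|^2)\big)^{N+1}$, which tends to $1$ for each
wave number $k$. Moreover $G\le\rho_N\le\Id$ and $\rho_N\le(N+1)G$,
see~\cite{BL}.

\begin{lemma}\label{admstab}
Let $u_0\in\bH$ and $f\in L^1(0,T;\bH)$. For $N\in\N$ and $\nu\ge0$,
problem~\eqref{adm} has a unique solution $w_{N,\nu}\in C([0,T];\bH_1)$, which
depends continuously on $\nu\ge0$. For every path $U$ on $[0,T]$,
\[
\limsup_{N\to\infty,\ \nu\to0}\ \sup_{0\le t\le T}\,
\max\big\{\|D_Nw_{N,\nu}-U\|,\ \|w_{N,\nu}-\overline U\|_1\big\}\le\sigma_0(U;u_0,f).
\]
\end{lemma}
\begin{proof}
For $z=D_Nw$ the problem reads
\[
\rho_N^{-1}(\p_t-\nu\Delta)z+B(z)=f,\qquad z(0)=\rho_Nu_0.
\]
The map $\rho_NB$ is bounded and quadratic from $\bH_1$ to itself. Picard's
iteration gives a unique local solution, continuous in $\nu$. Testing with $z$,
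as in~\cite{BL}, bounds $\|\rho_N^{-1/2}z\|$, which is a norm equivalent to
$\|z\|_1$. So the solution is global.

The path $U$ solves the same equation with the force
$F=\rho_N^{-1}(\p_t-\nu\Delta)U+B(U)$. Put $y=\|\rho_N^{-1/2}(z-U)\|$, so that
$\|z-U\|\le y$. Testing the difference of the equations with $z-U$ gives
$y'\le\|\g U\|_{L^\infty}y+\|f-F\|$. As $N\to\infty$ and $\nu\to0$, dominated
convergence of the Fourier series shows that $F\to\cE(U)$ in $L^1(0,T;\bH)$,
$y(0)\to\|u_0-U(0)\|$, and $D_N^{-1}U\to\overline U$ in $C([0,T];\bH_1)$. It
remains to note that $\|w-D_N^{-1}U\|_1=\|G^{1/2}\rho_N^{-1}(z-U)\|\le y$.
\end{proof}

\subsection{The cost of a path}
Given a force $f$, times $t_0<t_1$ and fields $u_0,u_1\in L^2(\T^3)^3$, we define
\[
J_f(t_0,u_0;t_1,u_1)=\inf_U\Big\{\|U(t_0)-u_0\|+\int_{t_0}^{t_1}\|\cE(U)-f\|\,dt+\|U(t_1)-u_1\|\Big\},
\]
the infimum being over paths on $[t_0,t_1]$. It is $1$-Lipschitz in $u_0$ and in
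$u_1$.

Paths can be glued. Let $U$ end and $U'$ start at time $t_1$, and extend $U$
smoothly beyond $t_1$. Fix a smooth non-increasing function $\chi$, equal to $1$
near $(-\infty,0]$ and to $0$ near $[1,\infty)$. For $t\ge t_1$ replace $U'$ by
\begin{equation}\label{glue}
U'+\chi\Big(\frac{t-t_1}{\eta}\Big)(U-U').
\end{equation}
On $[t_1,t_1+\eta]$ the force of this field has norm at most
$\eta^{-1}|\chi'|\,\|U(t_1)-U'(t_1)\|+C$, with $C$ independent of $\eta$. As
$\eta\to0$, the junction therefore costs at most $\|U(t_1)-U'(t_1)\|$. The same
is true with $\cE_\nu$ in place of $\cE$. Consequently
\begin{equation}\label{tri}
J_f(t_0,u_0;t_2,u_2)\le J_f(t_0,u_0;t_1,u_1)+J_f(t_1,u_1;t_2,u_2).
\end{equation}
For the same reason, if an end point is a smooth element of $\bH$, we may require
the paths to attain it exactly.

\section{Parallel flows}\label{sec:par}
In this section $f=0$ and the time is free. We put
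$d(u,u')=\inf_{S>0}J_0(0,u;S,u')$. This quantity satisfies the triangle
inequality and is $1$-Lipschitz in each argument.

\subsection{Stirring a scalar}
We regard real $L^2$ functions $Y,Y'$ on a torus as random variables, and we
denote by $\cW(Y,Y')$ the quadratic Wasserstein distance between their laws. We
use three standard facts~\cite{Vil}. First, $\cW(Y,Y')\le\|Y-Y'\|$. Second,
between two laws made of $n$ equal atoms some permutation is optimal. Third,
convergence for $\cW$ is equivalent to convergence in law together with
convergence of the second moments.

On $\T^2$, with coordinates $(X,y)$, let $\{H,\Theta\}=H_X\Theta_y-H_y\Theta_X$.
The next lemma is a form of the results of~\cite{Shn85,BG}.

\begin{lemma}\label{stir}
Let $\Theta_0,\Theta_1\in C^\infty(\T^2)$ and $\eps>0$. There is
$H\in C^\infty([0,1]\times\T^2)$ such that the solution of
$\p_s\Theta+\{H,\Theta\}=0$, $\Theta(0)=\Theta_0$, satisfies
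$\|\Theta(1)-\Theta_1\|\le\cW(\Theta_0,\Theta_1)+\eps$.
\end{lemma}
\begin{proof}
Approximate $\Theta_0,\Theta_1$ by functions constant on the squares of a fine
grid. It suffices to realize any permutation of the squares by a Hamiltonian
flow, outside a set of small measure. By composition, it suffices to exchange two
adjacent squares. Let $[-a,a]\times[-b,b]$ be their union and
$E=((X/a)^{2n}+(y/b)^{2n})^{1/n}$. This function is even and homogeneous of
degree two. Hence all its Hamiltonian orbits have the same period, and the
half-period map is $-\Id$. Take the Hamiltonian $F(E)$, where $F'$ is supported
in $(0,1)$ and equals $1$ on $[\delta,1-\delta]$. It is smooth, and constant
outside the rectangle. For $n$ large and $\delta$ small it exchanges the squares
up to a set of small measure.
\end{proof}

\subsection{Changing the profile}
A \emph{profile} is an $L^2$ field of zero mean which depends only on $x_3$ and
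is orthogonal to $\be_3$. Smooth profiles are steady Euler flows. A \emph{frame}
$(\ba,\bb)$ is either the straight pair $\be_1,\be_2$ or the diagonal pair
$(\be_1\pm\be_2)/\sqrt2$, in any order. We first show that one component of a
profile can be rearranged while the other is kept.

\begin{lemma}\label{pulse}
For every frame and all $V,Y,Y'\in L^2(\T)$ of zero mean,
\[
d(V\ba+Y\bb,\ V\ba+Y'\bb)\le\cW(Y,Y').
\]
\end{lemma}
\begin{proof}
By continuity we may assume that $V,Y,Y'$ are smooth. In this proof $x$ is the
coordinate along $\ba$, $y=x_3$, and $\omega=dV/dy$. Let $m$ be a positive integer
for a straight frame, and $\sqrt2$ times a positive integer for a diagonal one.
Then $(mx,y)$ maps $\T^3$ onto $\T^2$ and preserves the measure. For fields
depending only on $(x,y)$, the Euler equations reduce to the 2D equations in the
plane $(\ba,\be_3)$ and to the transport of the $\bb$-component. In particular,
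for $\Theta\in C^\infty(\T^2)$ of zero mean,
\[
[\Theta]_t=V(y)\,\ba+\Theta(X,y)\,\bb,\qquad X=m(x-tV(y)),
\]
is an exact solution.

\step{Step 1: undoing the shear}
We claim that
\begin{equation}\label{unshear}
d([\Theta]_t,[\Theta]_{t'})=0\qquad\text{for all }t,t'\in\R.
\end{equation}
Let $S$ be large. Put $j=\lfloor mSV/2\pi\rfloor+\mathbf 1_{[0,y_0]}$, with $y_0$
chosen so that $j$ has zero mean. Then $j$ takes integer values and
$|2\pi j/(mS)-V|\le2\pi/(mS)$. Let $V_S$ be a mollification of $2\pi j/(mS)$, and
$\widetilde V=V_S+(t'-t)V/S$. The field
\[
\widetilde V\ba+\Theta\big(m(x-tV-s\widetilde V),y\big)\bb,\qquad 0\le s\le S,
\]
is an exact solution. Its final $\bb$-component is $\Theta(m(x-t'V)-mSV_S,y)$. As
the mollification is removed, this tends in $L^2$ to the $\bb$-component of
$[\Theta]_{t'}$, by periodicity. Since $\|\widetilde V-V\|=O(1/S)$, the claim
follows.

\step{Step 2: a small pulse}
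Let $H\in C^\infty(\T^2)$ and $L>0$. Define
\[
M(t,y)=\frac{c(y)}{1+t^2\omega(y)^2},\qquad
\frac1{c(y)}=\int_{-L}^L\frac{dt}{1+t^2\omega(y)^2},\qquad
\psi=\frac1m\,M(t,y)H(X,y),
\]
and $z=(-\p_y\psi,\p_x\psi)$, a field in the plane $(\ba,\be_3)$. With
$\zeta=(t\omega,1)$ we have $z=MH_X\zeta+O(1/m)$. The remainder is $1/m$ times a
fixed smooth function of $(t,X,y)$, and $(\p_t+V\p_x)X=0$. Therefore
\[
(\p_t+V\p_x)z+z_2\,(\omega,0)=H_X\,\big[\p_t(M\zeta)+M(\omega,0)\big]+O(1/m).
\]
The scalar product of the bracket with $\zeta$ is $\p_t(M|\zeta|^2)=0$. So the
bracket equals $\beta(t,y)\,(1,-t\omega)$ for a smooth $\beta$, and the right-hand
side is $\g(m^{-1}\beta H)+O(1/m)$. Thus $z$ solves the Euler equations
linearized at $V\ba$, up to an error bounded by $C_L/m$. Moreover
\[
\frac1{c}\ge\int_{-L}^L\frac{dt}{(1+t^2\omega^2)^{3/2}}=\frac{2L}{\sqrt{1+L^2\omega^2}},
\qquad\text{so that}\qquad
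\|z(\pm L)\|\le\frac{\|H_X\|}{2L}+\frac{C_L}m .
\]
For small $h>0$ consider on $[-L,L]$ the path
\[
V\ba+hz+\Theta^t(X,y)\,\bb,\qquad
\Theta^t=\Theta-h\Big\{H\int_{-L}^tM\,ds,\ \Theta\Big\}.
\]
The $\bb$-component of its force is $\p_t\Theta^t+h\{MH,\Theta^t\}=O(h^2)$. The
planar component has norm at most $hC_L/m+O(h^2)$. Also $\Theta^{-L}=\Theta$ and
$\Theta^L=\Theta-h\{H,\Theta\}$. Using~\eqref{unshear} at both ends, we obtain
\begin{equation}\label{one}
d\big([\Theta]_0,\,[\Theta-h\{H,\Theta\}]_0\big)\le h\Big(\frac CL+\frac{C_L}m\Big)+C_{L,m}h^2 .
\end{equation}
The constants are uniform for $H,\Theta$ in bounded subsets of $C^\infty(\T^2)$.

\step{Step 3: many pulses}
Take $H(s)$ and $\Theta(s)$ from Lemma~\ref{stir}, with $\Theta_0=Y(y)$ and
$\Theta_1=Y'(y)$. They do not depend on $L$ or $m$. We have
$\Theta(s+h)=\Theta(s)-h\{H(s),\Theta(s)\}+O(h^2)$. Apply~\eqref{one} with $h=1/n$
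at $s=0,h,\dots,1-h$, add, and let $n\to\infty$. This gives
\[
d(V\ba+Y\bb,\ V\ba+Y'\bb)\le\frac CL+\frac{C_L}m+\cW(Y,Y')+\eps .
\]
Let $m\to\infty$, then $L\to\infty$, then $\eps\to0$.
\end{proof}

\begin{proposition}\label{profiles}
If $u,u'$ are profiles with $\|u\|=\|u'\|$, then $d(u,u')=0$.
\end{proposition}
\begin{proof}
Applying Lemma~\ref{pulse} twice, we get for any two profiles and any frame
\begin{equation}\label{marg}
d(v,v')\le\cW(v\cdot\ba,v'\cdot\ba)+\cW(v\cdot\bb,v'\cdot\bb).
\end{equation}
Every centered law on $\R^2$ with finite variance is the law of a profile. So we
may replace a profile, at no cost in either direction, by one whose components in
a given frame have the same laws and are \emph{independent}.

Start from $u$ and do this alternately in the straight and in the diagonal frame.
This produces profiles $u^0,u^1,\dots$ with $d(u,u^n)=d(u^n,u)=0$. By induction,
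in the frame used last, each component of $u^n$, $n\ge1$, is distributed as
$2^{-n/2}$ times a sum of $2^n$ independent variables. Half of them are copies of
$\pm u\cdot\be_1$ and half are copies of $\pm u\cdot\be_2$. By the central limit
theorem, both components converge for $\cW$ to the centered Gaussian of variance
$\|u\|^2/2$. The profiles $u'^{\,n}$ built from $u'$ have the same limit. Hence
$d(u^n,u'^{\,n})\to0$ by~\eqref{marg}.
\end{proof}

\subsection{Changing the direction}
A \emph{plane wave} is a steady Euler flow on $\R^3$ of the form
$[g,\xi,e](y)=g(\xi\cdot y)\,e$, where $g\in C^\infty(\T)$ has zero mean,
$\xi\ne0$, $|e|=1$ and $e\cdot\xi=0$. A set of plane waves is \emph{bounded} if
$g$ stays in a bounded subset of $C^\infty(\T)$ and $|\xi|+|\xi|^{-1}$ is bounded.
For a bounded function $h$ on $\R^3$ we use the seminorm
\[
|h|_*=\limsup_{r\to\infty}\ \sup_{y\in\R^3}\Big(\frac1{|B(y,r)|}\int_{B(y,r)}|h|^2\Big)^{1/2}.
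\]
For periodic functions this is the root mean square.

We shall modify many plane waves at once, at different places. The norm of
$L^1_tL^2_x$ then requires the errors to have a common majorant in time. This is
the reason for the next definition.

\begin{definition}\label{null}
A family of pairs $(W^0,W^1)$, taken from a bounded set of plane waves, is null if
for every $\eps>0$ there are $S>0$ and a bounded measurable $\gamma\ge0$ with
$\int_0^S\gamma\le\eps$ such that the following holds. For each pair there are
smooth $\Psi$ and $P$ on $\R\times\R^3$, whose derivatives of each order $\ge0$ are
bounded uniformly over the family, such that $W=\curl\Psi$ satisfies
\[
|W(0)-W^0|_*\le\eps,\qquad|W(S)-W^1|_*\le\eps,\qquad
|\p_sW+W\cdot\g W+\g P|_*\le\gamma(s)\ \text{ on }[0,S].
\]
\end{definition}

\begin{proposition}\label{waves}
In a bounded set of plane waves, the family of all pairs
$([g,\xi,e],[g',\xi',e'])$ with $\|g\|=\|g'\|$ is null.
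\end{proposition}
\begin{proof}
We use three rules.

(1) The images of a null family under all orthogonal maps of $\R^3$ form a null
family, with the same $S$ and $\gamma$.

(2) If $(W^0,W^1)$ and $(W^1,W^2)$ run through null families, so does
$(W^0,W^2)$. Indeed, apply~\eqref{glue} to $\Psi$ and $P$. On the interval of
length $\eta$ we may take $\gamma=2\eps\eta^{-1}|\chi'|+C$, where $C$ is uniform
over the families and independent of $\eta$.

(3) A family is null if, for every $\eps$, it lies within $\eps$ of a finite union
of null families, for the seminorm $|\cdot|_*$. Indeed, we make the durations equal
by gluing a steady plane wave at the end, and we add the majorants.

Two kinds of pairs form null families. The first kind is
\[
[g,\eta,e]\to[g',\eta,e'],\qquad|\eta|=1,\quad\|g\|=\|g'\|.
\]
By (1) we may take $\eta=\be_3$. A single pair is then null by
Proposition~\ref{profiles}, since a path on $\T^3$ is the curl of a periodic
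field. The family is totally bounded, so (3) applies.

The second kind is
\[
[g,\xi,e]\to[g,\xi',e],\qquad\xi\cdot\xi'=0.
\]
By (1) and (3) we may fix $g$ and take $\xi=\mu\be_1$, $\xi'=\mu'\be_2$,
$e=\be_3$. Apply Lemma~\ref{stir} to $\Theta_0=g(X)$ and $\Theta_1=g(y)$, which
have the same law. For $0\le s\le1/\delta$ put
\[
W=\Big(-\frac\delta\mu H_y,\ \frac\delta{\mu'}H_X,\ \Theta\Big)(\delta s,\mu y_1,\mu'y_2),\qquad P=0.
\]
This field is periodic and divergence-free, and has zero mean. The third equation
holds exactly, and the error in the first two is $O(\delta^2)$. At the ends, the
first two components are $O(\delta)$. These bounds are uniform in $\mu,\mu'$, so
it suffices to take $\delta$ small.

For a general pair choose unit vectors $\eta\perp\xi,e$, $\ \eta'\perp\xi',e'$ and
$\eta''\perp\eta,\eta'$. Put $a=\eta\times\eta''$ and $a'=\eta'\times\eta''$. We
conclude by applying (2) to the chain
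\begin{align*}
[g,\xi,e]&\to[g,\eta,e]\to[g,\eta,a]\to[g,\eta'',a]\\
&\to[g',\eta'',a']\to[g',\eta',a']\to[g',\eta',e']\to[g',\xi',e'].\qedhere
\end{align*}
\end{proof}

\section{Existence results}\label{sec:ex}
The aim of this section is Theorem~\ref{dense}. For $v\in\bH$, $K>0$ and
$\lambda\in\N$ we write
\[
(v,K)^\lambda=v+\sqrt{2K}\,\sin(\lambda x_3)\,\be_1 .
\]
The next proposition says that smooth Euler flows can follow any mean flow with a
positive Reynolds stress, provided that the \emph{total} energy is balanced.

\begin{proposition}\label{track}
Let $v$ and $f$ be paths on $[0,T]$. Let $R$ be a smooth field of positive definite
symmetric matrices, and $K(t)=\int\tr R(t)$. Assume that
\begin{equation}\label{sub}
\p_tv+\PP\g\cdot(v\otimes v+R)=f,\qquad\frac d{dt}\big(\|v\|^2+K\big)=2(f,v).
\end{equation}
Then
\[
\lim_{\lambda\to\infty}J_f\big(0,(v(0),K(0))^\lambda;\,T,(v(T),K(T))^\lambda\big)=0 .
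\]
\end{proposition}

The proof uses the following fields. Here $\langle\cdot\rangle$ is the mean over a
fast variable $\theta\in\T$.

\begin{definition}[Layered state]
A layered state is a quadruple $Z=(v,g,e,\phi)$ of smooth functions such that:
\begin{enumerate}
\item[1)] $v\in\bH$;
\item[2)] for some $n\in\Z^3\setminus\{0\}$, the function $\phi(x)-n\cdot x$ is
periodic and $|\g\phi-n|\le|n|/2$;
\item[3)] $e$ is a unit vector field on $\T^3$ with $e\cdot\g\phi=0$;
\item[4)] $g(x,\theta)$ is a function on $\T^3\times\T$ with $\langle g\rangle=0$
and $k:=\langle g^2\rangle>0$.
\end{enumerate}
We call $k$ its intensity, and we put $Z^\lambda(x)=v(x)+g(x,\lambda\phi(x))\,e(x)$.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{track}]
Extend $f$ smoothly to all times, with compact support. For $t\le t'$ define
\[
\cJ(t,Z;t',Z')=\inf\ \limsup_{\lambda\to\infty}J_f(t,Z^\lambda;t_\lambda,Z'^\lambda),
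\]
the infimum being over sequences with $t<t_\lambda\to t'$. Translating a path in
time by $o(1)$ changes its cost by $o(1)$, because $f$ is smooth. So $\cJ$ inherits
the triangle inequality~\eqref{tri}. By a diagonal argument, $\cJ$ is lower
semi-continuous in $t'$.

The proof has four steps. The first three provide the moves listed below, and the
last one combines them.
\[
\begin{array}{|c|l|c|c|}\hline
\text{Step}&\text{Move}&\text{Duration}&\text{Cost}\\ \hline
1&\text{change }g,e,\phi\text{, keeping }v\text{ and }k&0&0\\ \hline
2&\text{let the layers act on the mean flow}&\tau&O(\tau^2)\\ \hline
3&\text{change }k\text{, keeping }v\text{ and }\int k&0&0\\ \hline
\end{array}
\]

\step{Step 1: reorienting the layers}
We claim that $\cJ(t,Z;t,Z')=0$ if $Z$ and $Z'$ have the same $v$ and the same $k$.

We can pass through a third state with phase $n''\cdot x$, where $n''$ is an
integer vector orthogonal to $n$ and $n'$. By 2), $n''$ is nowhere parallel to
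$\g\phi$ or $\g\phi'$. So we may assume that $\g\phi$ and $\g\phi'$ are everywhere
linearly independent.

By Proposition~\ref{waves}, the pairs
\[
\big([g(x,\cdot),\g\phi(x),e(x)],\ [g'(x,\cdot),\g\phi'(x),e'(x)]\big),\qquad x\in\T^3,
\]
form a null family. Fix $\eps$, and take $S$ and $\gamma$ from
Definition~\ref{null}. Divide $\T^3$ into cubes $Q_i$ of small side $r$ and centers
$x_i$. Let $\Psi_i,P_i,W_i$ correspond to the pair at $x_i$. In this step the
constants in $O(\cdot)$ may depend on $\eps$, but not on $r$, $i$ or $\lambda$.

Put $c_i=v(x_i)$, $\xi_i=\g\phi(x_i)$ and $\xi_i'=\g\phi'(x_i)$. Let
$(\zeta_i,\zeta_i')$ be the basis dual to $(\xi_i,\xi_i')$ in the plane that they
span. On $Q_i$ define
\begin{align*}
\Phi_i(x)&=x+(\phi(x)-\xi_i\cdot x)\,\zeta_i+(\phi'(x)-\xi'_i\cdot x)\,\zeta'_i,\\
y_i(s,x)&=\lambda\Phi_i(x)-s\,c_i+S\,(\xi_i'\cdot c_i)\,\zeta_i' .
\end{align*}
Then $\g\Phi_i=\Id+O(r)$, and the phases match exactly at both ends:
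\begin{equation}\label{match}
\xi_i\cdot y_i(0,x)=\lambda\phi(x),\qquad\xi_i'\cdot y_i(S,x)=\lambda\phi'(x).
\end{equation}
For small $r$ the map $\Phi_i$ is injective, its Jacobian is at least $1/2$, and
its image lies in a ball of radius $2r$. Hence, with an absolute constant $C$,
\begin{equation}\label{avg}
\limsup_{\lambda\to\infty}\int_{Q_i}|h(y_i(s,x))|^2dx\le C\,|Q_i|\,|h|_*^2
\qquad\text{for every bounded }h.
\end{equation}
Choose $\chi_i\in C^\infty_c(Q_i)$ with $0\le\chi_i\le1$, equal to $1$ on an open
set $Q_i'$ with $|Q_i\setminus Q_i'|\le r^2|Q_i|$. For $0\le s\le S$ put
\[
U\Big(t+\frac s\lambda\Big)=v+\frac1\lambda\sum_i\curl_x\big[\chi_i\Psi_i(s,y_i)\big],
\qquad p=\sum_i\chi_iP_i(s,y_i).
\]
This is a path. On $Q_i'$, once $\lambda$ is large enough depending on $r$,
\begin{align*}
U&=c_i+W_i+O(r),&\lambda^{-1}\g U&=\g W_i+O(r),\\
\lambda^{-1}\p_tU&=(\p_s-c_i\cdot\g)W_i+O(r),&\lambda^{-1}\g p&=\g P_i+O(r),
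\end{align*}
where the right-hand sides are evaluated at $(s,y_i)$. Outside $\bigcup Q_i'$, a
set of measure at most $r^2$, the four left-hand sides are $O(1)$. Since
$\cE(U)=\PP(\p_tU+U\cdot\g U+\g p)$, inequality~\eqref{avg} gives
\[
\limsup_{\lambda\to\infty}\lambda^{-1}\|\cE(U)(t+s/\lambda)\|\le C\gamma(s)+O(r).
\]
We integrate in $s$ by Fatou's lemma, the integrand being bounded. The force $f$
contributes $O(1/\lambda)$. By~\eqref{match} and~\eqref{avg}, the distances of
$U(t)$ to $Z^\lambda$ and of $U(t+S/\lambda)$ to $Z'^\lambda$ are in the limit at
most $C\eps+O(r)$. So $\cJ(t,Z;t,Z')\le C\eps+O(r)$. Let $r\to0$ and then
$\eps\to0$. The claim is proved.

It follows that $\cJ$ depends on each state only through $(v,k)$. Comparing the
fields $v+\sqrt{2k}\sin(\lambda x_3)\be_1$, we also get
\begin{equation}\label{kick}
\cJ(t,v,k;t,v',k')\le\|v-v'\|+\|\sqrt k-\sqrt{k'}\| .
\end{equation}

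\step{Step 2: free evolution}
Let $e$ be a constant unit vector, parallel to an integer vector. Let $v\in\bH$,
$k>0$ and $q$ be smooth, where $q$ is an arbitrary real function. Define
\begin{equation}\label{rates}
\dot v=f(t)-\PP\g\cdot(v\otimes v+k\,e\otimes e),\qquad
\dot k=-v\cdot\g k-2k\,(e\otimes e):\g v-e\cdot\g q .
\end{equation}
We claim that for small $\tau>0$
\begin{equation}\label{free}
\cJ(t,v,k;\,t+\tau,v+\tau\dot v,k+\tau\dot k)\le C\tau^2,
\end{equation}
uniformly in $t$ and for $v,k,1/k,q$ in bounded subsets of $C^\infty$.

We first find $g$ with $\langle g\rangle=0$, $\langle g^2\rangle=k$ and
$\langle g^3\rangle=q$. Take $h\in C_c^\infty(0,\pi)$ with $\langle h\rangle=0$ and
$\langle h^2\rangle=1$, so concentrated that $M=\langle h^3\rangle>2\sup|q|k^{-3/2}$.
The map $\vartheta\mapsto\cos^3\vartheta-\sin^3\vartheta$ is a diffeomorphism from
$(0,\pi/2)$ onto $(-1,1)$. So there is a smooth $\vartheta(x)$ for which
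\[
g=\sqrt k\,\big(h(\theta)\cos\vartheta-h(\theta+\pi)\sin\vartheta\big)
\]
has the required moments.

For simplicity let the initial time be $0$. Choose a nonzero integer vector
$n\perp e$. Put $v^t=v+t\dot v$, and solve
\[
\p_t\phi+v^t\cdot\g\phi=0,\qquad\phi(0)=n\cdot x .
\]
Let $\xi=\g\phi$, and let $\Pi$ be the orthogonal projection onto $\xi^\perp$. With
a function $\dot g(x,\theta)$ of zero mean in $\theta$, to be chosen, define
\[
w(t,x,\theta)=(g+t\dot g)\,\Pi\,\big(e-t\,(e\cdot\g)v\big),\qquad
\Psi=-\frac{\xi\times\p_\theta^{-1}w}{|\xi|^2},
\]
where $\p_\theta^{-1}$ is the primitive of zero mean. Since $w\cdot\xi=0$, we have
$\xi\times\p_\theta\Psi=w$. Consider the path
\[
U=v^t+\lambda^{-1}\curl\big[\Psi(t,x,\lambda\phi)\big]
=v^t+\big(w+\lambda^{-1}\curl_x\Psi\big)(t,x,\lambda\phi).
\]
Let $b=\xi\cdot\curl_x\Psi$. Then $(\p_t+U\cdot\g)(\lambda\phi)=b$ and
$\p_\theta b=-\g_x\cdot w$. Therefore
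$\p_tU+U\cdot\g U=F(t,x,\lambda\phi)+O(1/\lambda)$, where
\[
F=\big(\p_t+(v^t+w)\cdot\g_x\big)(v^t+w)+b\,\p_\theta w .
\]
Integrating by parts in $\theta$, we find
$\langle F\rangle=\dot v+\g\cdot(v^t\otimes v^t+\langle w\otimes w\rangle)$. Thus
$\PP\langle F\rangle=f$ at $t=0$.

We turn to $\widetilde F=F-\langle F\rangle$. The value of $b$ at $t=0$ does not
depend on $\dot g$. Put
\[
\Gamma=v\cdot\g g+g\,e\cdot\g g+b|_{t=0}\,\p_\theta g,\qquad
\dot g=\langle\Gamma\rangle-\Gamma .
\]
At $t=0$ we have $\widetilde F=\p_tw+g\,(e\cdot\g)v-\dot g\,e$. Also
$\Pi\p_tw=\dot g\,e-g\,\Pi(e\cdot\g)v$, because $\Pi(\p_t\Pi)\Pi=0$. Hence
$\Pi\widetilde F=0$ at $t=0$. The remaining part of $\widetilde F$ has the form
$\beta\xi$ with $\langle\beta\rangle=0$. It is a pressure term, since
\[
\beta(t,x,\lambda\phi)\,\xi=\lambda^{-1}\g\big[(\p_\theta^{-1}\beta)(t,x,\lambda\phi)\big]+O(1/\lambda).
\]
We conclude that $\|\cE(U)-f\|\le Ct+C/\lambda$ on $[0,\tau]$.

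For small $\tau$, the fields $U(0)$ and $U(\tau)$ are within $O(1/\lambda)$ of the
realizations of two layered states. These have mean parts $v$ and $v+\tau\dot v$,
and intensities $k$ and $\langle|w(\tau)|^2\rangle$. At $t=0$ we have
$\langle w\cdot F\rangle=\langle w\cdot\Pi\widetilde F\rangle=0$. After an
integration by parts in $\theta$ this reads
\[
(\p_t+v\cdot\g)\langle|w|^2\rangle+2\langle w\otimes w\rangle:\g v+\g\cdot\langle|w|^2w\rangle=0 .
\]
So $\langle|w(\tau)|^2\rangle=k+\tau\dot k+O(\tau^2)$, and~\eqref{free} follows
with the help of~\eqref{kick}.

\step{Step 3: moving the energy}
We claim that $\cJ(t,v,k;t,v,k')=0$ if $\int k=\int k'$.

Write $k-k'$ as the divergence of a smooth field. Cut the segment from $k$ to $k'$
into short pieces, and each piece into three, one for each coordinate. If the
pieces are short enough, all the intermediate functions are positive. So we may
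assume that $k'=k-e\cdot\g Q$, where $e$ is a coordinate vector and $Q$ is smooth.

Put $k_s=k-s\,e\cdot\g Q$ for $0\le s\le1$. Let $\delta>0$ and $\tau=\delta/m$, with
$m$ a large integer. Apply~\eqref{free} to $(v,k_s)$ with $q=Q/\delta$.
By~\eqref{rates}, the state reached differs from $(v,k_{s+1/m})$ by at most $C\tau$,
where $C$ \emph{does not depend on} $\delta$. We correct this difference
by~\eqref{kick}. After $m$ such steps,
\[
\cJ(t,v,k;\,t+\delta,v,k')\le m\,(C\tau+C_\delta\tau^2)=C\delta+C_\delta\,\delta^2/m .
\]
Let $m\to\infty$, and then $\delta\to0$. The claim follows by lower
semi-continuity.

Hence $\cJ$ depends on each state only through $v$ and the number $K=\int k$, and
\begin{equation}\label{kick2}
\cJ(t,v,K;t,v',K')\le\|v-v'\|+|\sqrt K-\sqrt{K'}| .
\end{equation}

\step{Step 4: following the mean flow}
We return to the given $v(t)$ and $R(t)$. As in~\cite{Nash}, we write
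\[
R=\sum_{j=1}^Ir_j(t,x)\,e_j\otimes e_j,
\]
with smooth $r_j>0$ and constant unit vectors $e_j$ parallel to integer vectors.
Indeed, such vectors are dense in the sphere. So the compact range of $R$ lies in
the interior of the cone generated by finitely many $e_j\otimes e_j$. Near each
point of this interior, positive coefficients can be chosen as affine functions of
the matrix. We patch them by a partition of unity.

Fix $t$, and put $\alpha_j=K(t)^{-1}\int r_j(t)$, so that $\sum\alpha_j=1$. We
divide $[t,t+\tau]$ into intervals of lengths $\alpha_j\tau$. At the beginning of
the $j$-th interval we use Step~3 to make the intensity proportional to $r_j(t)$.
It then equals $r_j(t)/\alpha_j+O(\tau)$. Next we apply~\eqref{free} with $e=e_j$
and $q=0$. All the data in these $I$ moves stay in bounded subsets of $C^\infty$.
By~\eqref{rates}, at a cost $O(\tau^2)$ we go from $(v(t),K(t))$ to
\[
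\Big(v+\tau\big(f-\PP\g\cdot(v\otimes v+R)\big),\ \ K-2\tau\int R:\g v\Big)(t)+O(\tau^2).
\]
Now~\eqref{sub} gives $dK/dt=-2\int R:\g v$. So the state reached is
$(v,K)(t+\tau)+O(\tau^2)$, and by~\eqref{kick2}
\[
\cJ\big(t,v(t),K(t);\,t+\tau,v(t+\tau),K(t+\tau)\big)\le C\tau^2
\]
uniformly in $t$. Adding $T/\tau$ such inequalities and letting $\tau\to0$, we get
\[
\cJ(0,v(0),K(0);T,v(T),K(T))=0.
\]
Thus there are paths $U$ on $[0,T_\lambda]$, with $T_\lambda\to T$, whose cost
tends to zero. Put $\mu=T_\lambda/T$. The path $\mu U(\mu t)$ is defined on $[0,T]$
and has the force $\mu^2\cE(U)(\mu t)$. Its cost also tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
By~\eqref{glue} it suffices to attain $u_0$ and $u_1$ approximately. So we may
assume that $u_0$, $u_1$ and $f$ are trigonometric polynomials in $x$ of bounded
degree, and that $f$ is smooth in $t$.

Let $P_m$ be the projection onto the wave numbers $k$ with $\max_i|k_i|\le m$. Let
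$\mathcal F_m$ be the convolution with the product Fej\'er kernel of the same
degree. This kernel is a probability density, and $\mathcal F_mP_m=\mathcal F_m$.
For large $m$ and $\kappa\ge0$, let $z$ be the global solution of the ordinary
differential equation
\[
\p_tz+P_mB(z)+\kappa z=f,\qquad z(0)=u_0 .
\]
Put $v=\mathcal F_mz$ and $\Sigma=\g\Delta^{-1}v+(\g\Delta^{-1}v)^T$. Then
$\tr\Sigma=0$ and $\g\cdot\Sigma=v$. Given $\delta>0$, define
\begin{gather*}
R=\mathcal F_m(z\otimes z)-v\otimes v+\kappa\Sigma+c(t)\,\Id,\\
3c(t)=3\delta+2\int_0^t\big[(\mathcal F_m^2f-f,z)+\kappa\|z\|^2\big]ds .
\end{gather*}
We have $\|v\|^2+K=\|z\|^2+3c$. So~\eqref{sub} holds with the force
$\mathcal F_mf$. By Jensen's inequality,
$\mathcal F_m(z\otimes z)-v\otimes v\ge0$. Finally, $v(0)\to u_0$ and
$K(0)\to3\delta$ as $m\to\infty$.

a) Take $\kappa=0$. The energy of $z$ is bounded uniformly in $m$. So
$c\ge\delta/2$ on $[0,T]$ for large $m$, and then $R>0$. Proposition~\ref{track}
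gives a path which starts as close as we wish to $u_0$, if $\delta$ is small and
$m$ is large. Its force is as close as we wish to $\mathcal F_mf$, hence to $f$.

b) We may assume $u_0\ne0$. Take $f=0$. Then $c\ge\delta$ and
$|\Sigma|\le C_m\|u_0\|$. So $R>0$ for all times if $\kappa>0$ is small enough. As
$t\to\infty$ we have $v(t)\to0$ and $K(t)\to\|u_0\|^2+3\delta$. Let
$\ell^\lambda=\sqrt2\,\|u_0\|\sin(\lambda x_3)\be_1$. Proposition~\ref{track} shows
that $d(u_0,\ell^\lambda)\to0$ as $\lambda\to\infty$, and likewise
$d(-u_1,\ell^\lambda)\to0$. The symmetry $U(t)\mapsto-U(-t)$ gives
$d(-\ell^\lambda,u_1)\to0$. By Proposition~\ref{profiles},
$d(\ell^\lambda,-\ell^\lambda)=0$. Hence $d(u_0,u_1)=0$.
\end{proof}

\section{Passing to the limit when $N\to\infty$ and $\nu\to0$}\label{sec:lim}
\subsection{Generic forces}
We prove Theorem~\ref{main} in two steps: we construct the set $\mathcal G(u_0)$,
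and then we pass to the limit.

\step{Step 1: the residual set}
For an integer $j\ge1$, let $\mathcal O_j$ be the set of $f\in L^1(0,\infty;\bH)$
such that $\sigma_0(U;u_0,f)<1/j$ for some path $U$ on $[0,j]$. This set is open.
We show that it is dense.

Let $f$ and $\eps$ be given. By Theorem~\ref{dense} there is a path $U$ on $[0,j]$
with
\[
\|U(0)-u_0\|+\int_0^j\|\cE(U)-f\|\,dt<\eps .
\]
Let $\Lambda=\int_0^j\|\g U\|_{L^\infty}dt$. Choose a smooth $u_0'\in\bH$ with
$\|u_0'-u_0\|<\min\{\eps,e^{-\Lambda-1}/j\}$, and put
$U_\eta=U+\chi(t/\eta)(u_0'-U(0))$. For small $\eta$ we have
\[
\int_0^j\|\g U_\eta\|_{L^\infty}dt\le\Lambda+1,\qquad\int_0^j\|\cE(U_\eta)-f\|\,dt<2\eps .
\]
The force equal to $\cE(U_\eta)$ on $[0,j]$ and to $f$ afterwards lies in
$\mathcal O_j$, within $2\eps$ of $f$. By Baire's theorem,
$\mathcal G(u_0)=\bigcap_j\mathcal O_j$ is a dense $G_\delta$ set.

\step{Step 2: passing to the limit}
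Let $f\in\mathcal G(u_0)$, and choose paths $U_j$ on $[0,j]$ with
$\sigma_0(U_j;u_0,f)<1/j$. Each $U_i$ is a dissipative solution for the data
$(U_i(0),\cE(U_i))$, and these data tend to $(u_0,f)$ on every bounded interval. By
Lemma~\ref{stab},
\[
\limsup_{i\to\infty}\ \sup_{0\le t\le j}\|U_i-U_j\|\le1/j .
\]
So $U_j$ converges in $C([0,T];\bH)$, for every $T$, to a limit $u$. Strong
convergence allows us to pass to the limit in the equation and in the energy
equality. If $(u',R)$ is any dissipative solution with the same data,
Lemma~\ref{stab} gives $\|u'-U_j\|^2+\int\tr R\le1/j^2$. Hence $u'=u$ and $R=0$.
This proves i).

In ii), fix $j\ge T$ and restrict $U_j$ to $[0,T]$. We have
$\limsup_n\sigma_{\nu_n}(U_j;u_0^n,f^n)\le1/j$, because $U_j$ is smooth. By
Lemma~\ref{stab},
\[
\limsup_{n\to\infty}\sup_{0\le t\le T}\|u^n-u\|\le\frac2j,\qquad
\limsup_{n\to\infty}\ \nu_n\int_0^T\|\g u^n\|^2dt\le\frac1{2j^2}.
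\]
We let $j\to\infty$. In the same way Lemma~\ref{admstab} gives the convergences
in iii). Since $\|\overline z\|_1\le\|z\|$, property~\eqref{goal} follows from
them and from ii).\hfill$\Box$

\begin{remark}
The same sets are open and dense in the product $\bH\times L^1(0,\infty;\bH)$. By
the Kuratowski--Ulam theorem, there are arbitrarily small forces for which the
conclusions of Theorem~\ref{main} hold for a residual set of initial data.
\end{remark}

\subsection{An exceptional force}
To prove Theorem~\ref{sharp} we need Proposition~\ref{track} for mean flows which
are not smooth.

\begin{lemma}\label{rough}
Let $t_0<1$, and let $(v,R)$ be a dissipative Euler solution on $[t_0,2]$ with data
$(u_0,f)$. For every $\eta>0$ there is a path $U$ on $[t_0,1]$ with
\[
\|U(t_0)-u_0\|+\int_{t_0}^1\|\cE(U)-f\|\,dt<\eta,\qquad\|\overline U(1)-\overline v(1)\|<\eta .
\]
\end{lemma}
\begin{proof}
Let a subscript $\ell$ denote the average against a smooth probability kernel, over
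the times in $(t,t+\ell)$ and over a ball of radius $\ell$. Put
$R'=(v\otimes v+R)_\ell-v_\ell\otimes v_\ell+c(t)\Id$ and $K=\int\tr R'$, where $c$
is defined by
\[
\|v_\ell(t)\|^2+K(t)=\|u_0\|^2+\delta+2\int_{t_0}^t(f_\ell,v_\ell)\,ds .
\]
Then $(v_\ell,R',f_\ell)$ satisfies~\eqref{sub}. The energy inequality gives
$3c\ge\delta-o(1)$ as $\ell\to0$, uniformly on $[t_0,1]$. So $R'>0$ for small
$\ell$. By weak continuity,
\[
\|v_\ell(t_0)-u_0\|^2+K(t_0)=\delta+2\big(u_0,u_0-v_\ell(t_0)\big)\to\delta,
\qquad\overline{v_\ell}(1)\to\overline v(1).
\]
The filter of $\sin(\lambda x_3)\be_1$ tends to zero as $\lambda\to\infty$. So the
lemma follows from Proposition~\ref{track}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We use Sz\'ekelyhidi's mixing layers~\cite{Sze}. Let $\beta\in\{1/4,1/2\}$ and
$0<t\le2$. Let $\varrho$ be the distance from $x_3$ to $\pi\Z$, and put
\begin{gather*}
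V=\operatorname{sign}(\sin x_3)\min\Big\{1,\frac{\varrho}{\beta t}\Big\},\qquad
r=-\frac\beta2\operatorname{sign}(\cos x_3)\,(1-V^2),\qquad v^\beta=V\be_1,\\
R^\beta=r\,(\be_1\otimes\be_3+\be_3\otimes\be_1)+|r|\,(\be_1\otimes\be_1+\be_3\otimes\be_3)\ge0 .
\end{gather*}
Then $\p_tV+\p_3r=0$. So $(v^\beta,R^\beta)$ is an unforced dissipative solution
starting from $u_0$, and it has energy to spare:
\begin{equation}\label{spare}
\|v^\beta\|^2+\int\tr R^\beta=1-\frac{4\beta(1-\beta)}{3\pi}\,t\le1-\frac t{4\pi}.
\end{equation}

We may assume $\eps\le10^{-3}$. Let $t_j=2^{-j}$ for $j\ge1$. Let $\beta_j=1/4$ for
even $j$ and $\beta_j=1/2$ for odd $j$. We construct by induction a force $g_j$
supported in $[t_j,1]$, a viscosity $\nu_j\le1/j$, and a solution $U_j$
of~\eqref{nse} on $[0,1]$ with viscosity $\nu_j$, datum $u_0$ and force
$f_j=g_1+\dots+g_j$. It will be smooth for $t>0$, with
$\Lambda_j=\int_0^1\|\g U_j\|_{L^\infty}dt<\infty$. We start from $f_0=0$ and
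$\Lambda_0=0$, and we require
\begin{equation}\label{ind}
\int_0^1\|g_j\|\,dt<\eta_j:=\eps\,2^{-j}\min_{i<j}e^{-\Lambda_i},\qquad
\Big\|\overline{U_j}(1)-\overline{v^{\beta_j}}(1)-\int_0^1\overline{f_{j-1}}\,dt\Big\|<\eta_j .
\end{equation}

Suppose that this is done up to $j-1$. The integral $\int_0^t\|f_{j-1}\|$ is at most
$2\eps t$, and it vanishes for $t\le2t_j$. So it is at most $4\eps(t-t_j)$ for
$t\ge t_j$. On $[t_j,2]$ put
\[
v^*(t)=v^{\beta_j}(t-t_j),\qquad v=v^*+\int_0^tf_{j-1}\,ds,\qquad M=v^*\otimes v^*-v\otimes v,
\]
and $R=R^{\beta_j}(t-t_j)+M+|M|\,\Id\ge0$. Then
$\p_tv+\PP\g\cdot(v\otimes v+R)=f_{j-1}$. We have
\[
3\int|M|\le36\,\eps\,(t-t_j),\qquad2\Big|\int_{t_j}^t(f_{j-1},v)\,ds\Big|\le16\,\eps\,(t-t_j),
\]
and $52\eps<1/(4\pi)$. By~\eqref{spare}, $(v,R)$ is a dissipative solution on
$[t_j,2]$ with data $(u_0,f_{j-1})$.

Let $U$ be the path given by Lemma~\ref{rough} with $\eta=\eta_j/2$. On $[0,t_j]$,
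where $f_{j-1}=0$, the parallel flow $e^{\nu t\Delta}u_0$ solves~\eqref{nse}. Its
gradient is bounded by $C(\nu t)^{-1/2}$. As $\nu\to0$, its value at $t_j$ tends to
$u_0$ and $\nu\Delta U\to0$. We choose $\nu_j$ small and glue this flow to $U$
by~\eqref{glue}. We call the result $U_j$, and we set
$g_j=\cE_{\nu_j}(U_j)-f_{j-1}$ on $[0,1]$. Then~\eqref{ind} holds.

Let $f=\sum g_j$, so that $\int\|f\|\,dt\le\eps$. Lemma~\ref{stab} applies to $U_j$:
extend $U_j$ smoothly beyond $t=1$, use the paths $U_j(\cdot+s)$, and let $s\to0$.
Thus every Leray--Hopf solution with data $(u_0,f)$ and viscosity $\nu_j$ satisfies
\[
\|u_{\nu_j}(1)-U_j(1)\|\le e^{\Lambda_j}\sum_{i>j}\eta_i\le\eps\,2^{-j}.
\]
By~\eqref{ind}, $\overline{u_{\nu_j}}(1)-\int_0^1\overline f\,dt$ tends to
$\overline{v^{1/4}}(1)$ along even $j$, and to $\overline{v^{1/2}}(1)$ along odd $j$.
These limits differ because $G$ is injective. On the other hand, for fixed $N$,
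$w_{N,\nu_j}(1)$ converges by Lemma~\ref{admstab}. The theorem follows with
$c=\frac12\|\overline{v^{1/4}}(1)-\overline{v^{1/2}}(1)\|$.
\end{proof}

\end{document}
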